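\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[prop]{Example}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\newtheorem{prob}[prop]{Problem}

\newcommand{\leading}{\mathsf{in}}
\newcommand{\kk}{\Bbbk}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sw}{\mathsf{sw}}
\newcommand{\se}{\mathsf{se}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}

\title{Gr\"{o}bner degenerations of nilpotent orbit closures and rank varieties}
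\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffin's ideals are the restrictions to diagonal matrices of the ideals of the Eisenbud--Saltman rank varieties, a family that contains the closure of every nilpotent conjugacy class. We determine the initial ideal of every rank variety, in every characteristic, for a class of monomial orders containing the graded reverse lexicographical order. It is squarefree and has explicit generators, so we obtain a monomial basis of the coordinate ring. The reduced Gr\"{o}bner basis has integer coefficients and depends on neither the field nor the order. Geometrically, a rank variety degenerates to the reduced union of the matrix Schubert varieties of the partial permutations it contains. The same statements hold for cyclic quivers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field, $n$ a positive integer and $\lambda$ a partition with $1 \leq |\lambda| \leq n$. Put $r_i := n - \lambda_1 - \cdots - \lambda_i$. Eisenbud and Saltman~\cite{ES} introduced the \emph{rank variety}
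$$
\X_{n,\lambda} := \{ X \in \mathrm{Mat}_{n \times n}(\kk) : \rk X^i \leq r_i \textrm{ for } 1 \leq i \leq \ell(\lambda) \}.
$$
Write $\I_{n,\lambda}$ for its vanishing ideal in $S := \kk[x_{ab} : 1 \leq a,b \leq n]$. Griffin~\cite{G} showed that, in characteristic zero, setting the off-diagonal variables to zero turns $\I_{n,\lambda}$ into his ideal $I_{n,\lambda,\infty}$. Rank varieties interpolate between two classical families.
\begin{itemize}
\item If $|\lambda| = n$, then $\X_{n,\lambda}$ is the closure of the nilpotent conjugacy class with Jordan type $\lambda'$. Its intersection with the diagonal is cut out by the Tanisaki ideal, which presents the cohomology of a Springer fiber~\cite{DP,Ta}.
\item If $\lambda$ has one part, then $\X_{n,\lambda}$ is a determinantal variety.
\end{itemize}

Generators of $\I_{n,\lambda}$ in characteristic zero were found by Weyman~\cite{W}, and minimal generators for nilpotent classes by Huang~\cite{Hu}. Generators alone do not give a basis of the coordinate ring. For determinantal varieties, Sturmfels~\cite{Stu} obtained a monomial basis by computing the initial ideal, and Knutson and Miller~\cite{KM} extended this to matrix Schubert varieties. Strickland~\cite{Str} found a basis of products of minors for matrices of square zero. On the diagonal, Yu~\cite{Y} constructed a Gr\"{o}bner basis of every Griffin ideal, with integer coefficients and leading coefficients one. We are not aware of an earlier description of an initial ideal of $\I_{n,\lambda}$ itself for general $\lambda$, even when $|\lambda| = n$.

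In this paper, we give such a description. For a set $F$ of cells of the $n \times n$ grid, let $\rho_F(a,b)$ be the largest size of an antidiagonal of $F$ within the first $a$ rows and first $b$ columns. Define
\begin{equation}
\label{EQ: tau}
\tau_i(F) := \max \Big( \sum_{j=1}^{i} \rho_F(m_{j-1},m_j) - \sum_{j=1}^{i-1} m_j \Big),
\end{equation}
where $m_0 = m_i = n$ and the maximum is over $0 \leq m_1, \dots, m_{i-1} \leq n$. This is a combinatorial version of $\rk X^i$. Theorem~\ref{T: main} says the following for every $\kk$, and for a class of orders containing the graded reverse lexicographical order.
\begin{itemize}
\item A monomial with support $F$ is a standard monomial of $\I_{n,\lambda}$ if and only if $\tau_i(F) \leq r_i$ for $1 \leq i \leq \ell(\lambda)$. Thus these monomials form a basis of $\kk[\X_{n,\lambda}]$, and the initial ideal is squarefree.
\item The variety $\X_{n,\lambda}$ degenerates flatly to the reduced union of the matrix Schubert varieties $\Omega_w$, where $w$ ranges over the partial permutation matrices in $\X_{n,\lambda}$.
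\item One set of integer polynomials is the reduced Gr\"{o}bner basis for all fields and all these orders.
\end{itemize}
We deduce positive formulas for the degree and the equivariant class of a nilpotent orbit closure, and a monomial basis for the closure of every conjugacy class of complex matrices. We also extend the theorem to cyclic quivers.

The closest earlier work is that of Knutson, Miller and Shimozono~\cite{KMS}, who degenerate equioriented type $A$ quiver loci to unions of products of matrix Schubert varieties (see also~\cite{KKR}). We apply their degeneration to the quiver with one loop, and we use minors of a block matrix of the kind introduced by Zelevinsky~\cite{Z}. The new difficulty is that a path goes around the loop several times, so the leading monomials of these minors have repeated variables. We remove the repetitions by Knutson's method~\cite{K} of combining a Frobenius splitting with a monomial order. Nilpotent orbit closures were split by Mehta and van der Kallen~\cite{MK}. Like theirs, and like that of He and Thomsen~\cite{HT}, our splitting is pushed forward along the flag variety. We build it in coordinates because we need its leading term.

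Our Gr\"{o}bner basis is given by a formula in each positive characteristic. In characteristic zero we determine all the leading monomials, but we have closed formulas for only some of the polynomials.
\begin{prob}
Find a closed formula over $\mathbb{Z}$ for a Gr\"{o}bner basis of $\I_{n,\lambda}$.
\end{prob}

Here is the plan. In \S\ref{S: Background}, we parametrize rank varieties and reduce the main theorem to two containments of monomial ideals. In \S\ref{S: spirals}, we introduce spirals, which index the generators of the initial ideal, and prove the first containment. In \S\ref{S: construction}, we build a polynomial from each spiral, which gives the second containment and the main theorem. The applications and the case of cyclic quivers are in \S\ref{S: applications}.

\section{Background}
\label{S: Background}

\subsection{Parametrizing $\X_{n,\lambda}$}

Write $[m] := \{1, \dots, m\}$ and $(m,n] := [n] \setminus [m]$. Let $\ell := \ell(\lambda)$ and $c_i := \lambda_1 + \cdots + \lambda_i$, with $c_0 = 0$. Let $H$ be the space of $n \times n$ matrices that vanish on the southwest rectangles
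$$
D_i := (c_{i-1}, n] \times [c_i], \qquad 1 \leq i \leq \ell.
$$
The next lemma is standard (compare~\cite{ES}). We include a proof valid in every characteristic.

\begin{lemma}
\label{L: param}
The matrices $LYL^{-1}$, with $L$ lower unitriangular and $Y \in H$, form a dense subset of $\X_{n,\lambda}$. The variety $\X_{n,\lambda}$ is irreducible of codimension $\sum_i \lambda_i^2$.
\end{lemma}

\begin{proof}
A matrix $X$ is conjugate to an element of $H$ exactly when there is a flag $0 = V_0 \subset V_1 \subset \cdots \subset V_\ell \subseteq \kk^n$ with $\dim V_i = c_i$ and $XV_i \subseteq V_{i-1}$. Then $X^i V_i = 0$, so $X \in \X_{n,\lambda}$.

Conversely, take $X \in \X_{n,\lambda}$. Choose $V_1 \subseteq \ker X$ of dimension $\lambda_1$, comparable with every member of the chain $\ker X \cap \operatorname{im} X^i$. Let $\bar X$ be the induced map on $\kk^n/V_1$, and let $1 \leq i < \ell$. If $V_1 \supseteq \ker X \cap \operatorname{im} X^i$, then $\bar X^i$ kills $(\ker X^{i+1})/V_1$. Otherwise $V_1 \subseteq \operatorname{im} X^i$, and $\dim \ker \bar X^i = \dim \ker X^i \geq c_i$. In both cases $\dim \ker \bar X^i \geq c_{i+1} - \lambda_1$. Induction on $\ell$ gives the rest of the flag.

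The space $H$ is stable under conjugation by invertible upper triangular matrices $B$, and the products $LB$ are dense in $GL_n$. This proves density and irreducibility. The pairs $(V_\bullet, X)$ form a vector bundle of rank $n^2 - \sum_i \lambda_i(n - c_{i-1})$ over a flag variety of dimension $\sum_i \lambda_i (n - c_i)$. The flag is determined by $X$ on the nonempty open set where $\rk X^i = r_i$ for all $i \leq \ell$. This gives the codimension.
\end{proof}

Let $L$ be the lower unitriangular matrix with indeterminate entries $t_{ab}$, $a > b$. By Lemma~\ref{L: param}, $\I_{n,\lambda}$ is the kernel of the substitution
\begin{equation}
\label{EQ: psi}
\psi: S \longrightarrow \kk[t] \otimes \kk[H], \qquad X \longmapsto LYL^{-1}.
\end{equation}
Notice that $\psi$ is defined over $\mathbb{Z}$, and that $\I_{n,\lambda}$ is homogeneous.

\subsection{Monomial orders}

For a monomial order $<$, we write $\leading_<$ for leading monomials and initial ideals. The monomials outside $\leading_<(I)$ are the \emph{standard monomials} of $I$, and they descend to a basis of $S/I$. For a set $F$ of cells, put $x^F := \prod_{(a,b) \in F} x_{ab}$. An \emph{antidiagonal} is a set of cells $(a_1,b_1), \dots, (a_k,b_k)$, possibly empty, with $a_1 > \cdots > a_k$ and $b_1 < \cdots < b_k$. Let $[R|C]$ denote the minor of $X = (x_{ab})$ with row set $R$ and column set $C$.

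\begin{defn}
A monomial order on $S$ is \emph{admissible} if
\begin{itemize}
\item $x_{ab} > x_{a'b'}$ whenever $a \leq a'$, $b \leq b'$ and $(a,b) \neq (a',b')$, and
\item $x_{ab'}x_{a'b} > x_{ab}x_{a'b'}$ whenever $a < a'$ and $b < b'$.
\end{itemize}
\end{defn}

For instance, the graded reverse lexicographical order with $x_{11} > x_{12} > \cdots > x_{1n} > x_{21} > \cdots > x_{nn}$ is admissible. From now on $<$ is any admissible order. The second condition implies that $\leading_< [R|C] = x^A$, where $A$ is the antidiagonal with rows $R$ and columns $C$. Write $R \leq R'$ if each element of $R$ is at most the corresponding element of $R'$, both sets being listed increasingly. The first condition then gives
\begin{equation}
\label{EQ: compare}
\leading_< [R|C] > \leading_< [R'|C'] \quad \textrm{if } R \leq R',\ C \leq C' \textrm{ and } (R,C) \neq (R',C').
\end{equation}

\subsection{Matrix Schubert varieties}

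A \emph{partial permutation} is a $0,1$-matrix $w$ with at most one $1$ in each row and column. Let $\rho_w(a,b)$ be the number of its $1$s in $[a] \times [b]$. The \emph{matrix Schubert variety} $\Omega_w$ is the closure of the set of products $Lw'U$, where $L$ is lower unitriangular, $U$ is upper unitriangular, and $w'$ has the same support as $w$. Let $I_w$ be its vanishing ideal. Let $J_w$ be generated by the $x^A$ such that, for some $a$ and $b$, the antidiagonal $A$ lies in $[a] \times [b]$ and $|A| > \rho_w(a,b)$.

\begin{thm}[{\cite[Theorems A and B]{KM}, \cite[Chapters 15 and 16]{MS}}]
\label{T: KM}
Let $w$ be a partial permutation, possibly rectangular. If the leading term of every minor is its antidiagonal term, then $\leading_<(I_w) = J_w$. For the grading $\deg x_{ab} = y_a - z_b$, the multidegree of $\Omega_w$ is the double Schubert polynomial $\mathfrak{S}_w(y;z)$.
\end{thm}

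Let $\W_{n,\lambda}$ be the set of partial permutations that belong to $\X_{n,\lambda}$. Give $x_{ab}$ the \emph{weight} $a+b$. For a homogeneous $g \in S$, let $g^0$ be the sum of its terms of least weight. The $g^0$ with $g \in \I_{n,\lambda}$ span an ideal $\I^0_{n,\lambda}$ with the same Hilbert function as $\I_{n,\lambda}$. It defines a flat degeneration of $\X_{n,\lambda}$.

\begin{lemma}
\label{L: limit}
If $w \in \W_{n,\lambda}$, then $\I^0_{n,\lambda} \subseteq I_w$.
\end{lemma}

\begin{proof}
Take $L$, $w'$ and $U$ as in the definition of $\Omega_w$. Let $d = \operatorname{diag}(z, z^2, \dots, z^n)$ and
$$
X(z) := L \, (d^{-2}U^{-1}d^2) \, w' \, U \, (d^2L^{-1}d^{-2}).
$$
The two matrices in parentheses are polynomial in $z$ and equal the identity at $z = 0$. Hence $X(0) = Lw'U$. For $z \neq 0$,
$$
dX(z)d = P \, (dw'd) \, P^{-1}, \qquad \textrm{where } P = dLd^{-2}U^{-1}d.
$$
The matrix $dw'd$ has the same support as $w$, so its powers have the same ranks as those of $w$. Therefore $dX(z)d \in \X_{n,\lambda}$. If $g \in \I_{n,\lambda}$ is homogeneous and $g^0$ has weight $e$, then the coefficient of $z^e$ in $g(dX(z)d) = 0$ is $g^0(Lw'U)$. So $g^0$ vanishes on $\Omega_w$.
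\end{proof}

\begin{lemma}
\label{L: main}
Suppose a monomial ideal $\M$ satisfies
$$
\bigcap_{w \in \W_{n,\lambda}} J_w \ \subseteq \ \M \ \subseteq \ \leading_<(\I_{n,\lambda}).
$$
Then both containments are equalities, and $\I^0_{n,\lambda} = \bigcap_{w \in \W_{n,\lambda}} I_w$.
\end{lemma}

\begin{proof}
Let $K = \bigcap_w I_w$. Lemma~\ref{L: limit} gives $\I^0_{n,\lambda} \subseteq K$, and Theorem~\ref{T: KM} gives $\leading_<(K) \subseteq \bigcap_w J_w$. Taking dimensions in any fixed degree,
$$
\dim \I_{n,\lambda} = \dim \I^0_{n,\lambda} \leq \dim K \leq \dim \bigcap_w J_w \leq \dim \M \leq \dim \leading_<(\I_{n,\lambda}) = \dim \I_{n,\lambda}.
$$
So equality holds throughout.
\end{proof}

In the next two sections we define $\M$ and verify these two containments.

\section{Finding generators of $\leading_<(\I_{n,\lambda})$ via spirals}
\label{S: spirals}

\subsection{Spirals}

\begin{defn}
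\label{D: spiral}
A \emph{spiral} $\gamma$ of \emph{length} $i$ consists of integers $m_0, \dots, m_i$ between $0$ and $n$, with $m_0 = m_i = n$, and antidiagonals
$$
A_j \subseteq [m_{j-1}] \times [m_j], \qquad 1 \leq j \leq i.
$$
Its \emph{support} is $A_1 \cup \cdots \cup A_i$, and its \emph{value} is $\sum_{j=1}^i |A_j| - \sum_{j=1}^{i-1} m_j$. It is \emph{forbidden} if $i \leq \ell$ and its value exceeds $r_i$. Let $\M_{n,\lambda}$ be the ideal generated by the $x^F$, where $F$ is the support of a forbidden spiral.
\end{defn}

To explain the name, glue the top edge of the grid to its left edge. The antidiagonals then join into a path that winds $i$ times around the northwest corner. They are allowed to overlap. The number $\tau_i(F)$ of~\eqref{EQ: tau} is the largest value of a spiral of length $i$ with support contained in $F$. So a monomial with support $F$ lies outside $\M_{n,\lambda}$ exactly when $\tau_i(F) \leq r_i$ for $1 \leq i \leq \ell$.

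\begin{exa}
\label{E: 22}
Let $n = 4$ and $\lambda = (2,2)$, so $r_1 = 2$, $r_2 = 0$, and $\X_{n,\lambda}$ is the set of matrices of square zero. The spiral with $m_1 = 1$ and $A_1 = A_2 = \{(1,1)\}$ has value $1$. So does the spiral with $m_1 = 2$, $A_1 = \{(1,2)\}$ and $A_2 = \{(2,3),(1,4)\}$. The minimal generators of $\M_{n,\lambda}$ are $x_{11}$, the nine monomials $x_{1b}x_{a1}$ with $a,b \geq 2$, and
\begin{gather*}
x_{13}x_{22},\quad x_{14}x_{22},\quad x_{22}x_{31},\quad x_{22}x_{41},\quad x_{13}x_{32},\quad x_{23}x_{31},\quad x_{23}x_{32},\\
x_{14}x_{23}x_{42},\quad x_{14}x_{33}x_{42},\quad x_{24}x_{32}x_{41},\quad x_{24}x_{33}x_{41},\quad x_{24}x_{33}x_{42},\\
x_{12}x_{14}x_{23},\quad x_{21}x_{32}x_{41}.
\end{gather*}
The last two do not come from antidiagonals. Hence, by Theorem~\ref{T: main} below, linear combinations of minors of $X$, such as Weyman's generators, do not suffice for a Gr\"{o}bner basis.
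\end{exa}

\subsection{From sets of cells to partial permutations}

We now prove the first containment required by Lemma~\ref{L: main}.

\begin{prop}
\label{P: first}
We have $\bigcap_{w \in \W_{n,\lambda}} J_w \subseteq \M_{n,\lambda}$.
\end{prop}

For a partial permutation $v$, define $\tau_i(v)$ by~\eqref{EQ: tau} with $\rho_v$ in place of $\rho_F$. Write $v \leq w$ if $\rho_v(a,b) \leq \rho_w(a,b)$ for all $a$ and $b$. The proposition follows from two lemmas.

\begin{lemma}
\label{L: Step 1}
For every set of cells $F$, there is a partial permutation $v$ with $\rho_v = \rho_F$.
\end{lemma}

\begin{lemma}
\label{L: Step 2}
For every $n \times n$ partial permutation $v$, there is a partial permutation $w \geq v$ with $\rk w^i \leq \tau_i(v)$ for all $i \geq 1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{P: first}]
Take a monomial outside $\M_{n,\lambda}$, and let $F$ be its support. The lemmas give $w$ with $\rho_w \geq \rho_F$ and $\rk w^i \leq \tau_i(F) \leq r_i$ for $i \leq \ell$. The second property says $w \in \W_{n,\lambda}$. The first says that the monomial is not in $J_w$.
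\end{proof}

\begin{proof}[Proof of Lemma~\ref{L: Step 1}]
This is the usual path switching argument. Consider the planar directed graph on $\{0, \dots, n\}^2$ with edges $(a,b) \to (a-1,b)$ and $(a,b) \to (a,b+1)$, and with a diagonal edge $(a,b-1) \to (a-1,b)$ for each $(a,b) \in F$. Then $\rho_F(a,b)$ is the largest number of diagonal edges on a path from $(a,0)$ to $(0,b)$. A path from $(a-1,0)$ to $(0,b)$ and a path from $(a,0)$ to $(0,b-1)$ must share a vertex. Exchanging their tails shows that the integer
$$
v_{ab} := \rho_F(a,b) + \rho_F(a-1,b-1) - \rho_F(a-1,b) - \rho_F(a,b-1)
$$
is non-negative. Row $a$ of $v$ has sum $\rho_F(a,n) - \rho_F(a-1,n) \leq 1$, and the same holds for columns. So $v$ is a partial permutation, and $\rho_v = \rho_F$ by telescoping.
\end{proof}

The next proof uses cyclic shifts in the sense of Geck and Pfeiffer~\cite{GPf}. Fix $1 \leq j < n$, and let $s$ be the matrix of the transposition $(j,j+1)$. For any partial permutation $v$, the matrices $v$ and $vs$ are comparable. Name them so that $v^- \leq v^+$. Their rank functions agree with $\rho_v$ at $(a,b)$ when $b \neq j$, while
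\begin{equation}
\label{EQ: pm}
\begin{split}
\rho_{v^-}(a,j) &= \max\{\rho_v(a,j-1),\ \rho_v(a,j+1) - 1\},\\
\rho_{v^+}(a,j) &= \min\{\rho_v(a,j-1) + 1,\ \rho_v(a,j+1)\}.
\end{split}
\end{equation}
In particular, $v \leq w$ implies $v^+ \leq w^+$.

\begin{proof}[Proof of Lemma~\ref{L: Step 2}]
We induct on $n$, and for fixed $n$ on the sum of the indices of the nonzero rows of $v$. If $v$ has no zero row, then taking every $m_j = n$ shows $\tau_i(v) \geq n$, so $w = v$ works. This includes $n = 0$. Two cases remain.

\smallskip
\noindent\textbf{Case 1:} For some $j$, row $j$ of $v$ is zero and row $j+1$ is not. Let $v' := (sv)^-$. Its nonzero rows have a smaller index sum, and $\rho_{v'}(a,b) = \rho_v(a,b)$ whenever $a \neq j$ and $b \neq j$.

We claim $\tau_i(v') \leq \tau_i(v)$. Take a sequence $m_0, \dots, m_i$ attaining $\tau_i(v')$, and suppose $m_k = j$. Then $0 < k < i$, and the terms involving $m_k$ are
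$$
\rho_{v'}(a,j) - j + \rho_{v'}(j,b), \qquad \textrm{where } a = m_{k-1},\ b = m_{k+1}.
$$
By~\eqref{EQ: pm}, $\rho_{v'}(a,j)$ equals $\rho_{v'}(a,j-1)$ or $\rho_{v'}(a,j+1) - 1$. Replace $m_k$ by $j-1$ or $j+1$ accordingly. The sum does not decrease, because $\rho_{v'}(j,b)$ is at most both $\rho_{v'}(j-1,b) + 1$ and $\rho_{v'}(j+1,b)$. So some optimal sequence avoids $j$, and on such a sequence $v$ and $v'$ give the same sum. This proves the claim.

By induction there is $w' \geq v'$ with $\rk (w')^i \leq \tau_i(v)$ for all $i$. We have $(w')^+ \geq (v')^+ \geq sv$. So the rank functions of both $(w')^+$ and $s(w')^+$ are at least $\rho_v(a,b)$ at every $(a,b)$ with $a \neq j$. The same holds at $a = j$, since $\rho_v(j,b) = \rho_v(j-1,b)$. One of these two matrices equals $w'$ or $sw's$. It is conjugate to $w'$, and we take it as $w$.

\smallskip
\noindent\textbf{Case 2:} The nonzero rows of $v$ are $1, \dots, r$, with $r < n$. Let $\bar v$ be the northwest $r \times r$ corner of $v$. A sequence $(r, m_1, \dots, m_{i-1}, r)$ for $\bar v$ gives the sequence $(n, m_1, \dots, m_{i-1}, r, n)$ for $v$. The two sums are equal, since $\rho_v(n,b) = \rho_v(r,b)$ and $\rho_v(r,n) = r$. Hence $\tau_i(\bar v) \leq \tau_{i+1}(v)$.

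By induction there is $\bar w \geq \bar v$ with $\rk \bar w^i \leq \tau_i(\bar v)$. Let $a_1 < \cdots < a_e$ be its zero rows. Then $e \leq r - \rk \bar v \leq n - r$. Let $w$ be the $n \times n$ matrix with northwest corner $\bar w$, with $1$s at $(a_1, r+1), \dots, (a_e, r+e)$, and with zeros elsewhere. For $a \leq r \leq b$,
$$
\rho_w(a,b) = \min\{a,\ \rho_{\bar w}(a,r) + b - r\} \geq \rho_v(a,b).
$$
Rows $r+1, \dots, n$ vanish in both $v$ and $w$, so $w \geq v$. Finally, $\rk w = r = \tau_1(v)$. For $i \geq 1$, the top $r$ rows of $w^{i+1}$ equal $\bar w^i$ times the top $r$ rows of $w$. Thus $\rk w^{i+1} \leq \rk \bar w^i \leq \tau_{i+1}(v)$.
\end{proof}

\section{Construction of the Gr\"{o}bner basis}
\label{S: construction}

For each forbidden spiral with support $F$, we need an element of $\I_{n,\lambda}$ with leading monomial $x^F$. We first find one in which overlapping cells are counted with multiplicity.

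\subsection{The minor of a spiral}

Let $Z_i$ be the matrix with $i \times i$ blocks
$$
Z_i := \begin{pmatrix}
X & & & \\
1 & X & & \\
 & \ddots & \ddots & \\
 & & 1 & X
\end{pmatrix},
$$
where $1$ is the $n \times n$ identity. Let $\gamma$ be a spiral of length $i$, and let $R_j$ and $C_j$ be the sets of rows and columns of $A_j$. Define $\Delta_\gamma$ as the minor of $Z_i$ that uses rows $R_j \cup (m_{j-1},n]$ of the $j$th block row and columns $C_j \cup (m_j,n]$ of the $j$th block column. Its size is $(i-1)n$ plus the value of $\gamma$.

\begin{lemma}
\label{L: minor}
We have $\leading_<(\Delta_\gamma) = x^{A_1} \cdots x^{A_i}$. If $\gamma$ is forbidden, then $\Delta_\gamma \in \I_{n,\lambda}$.
\end{lemma}

\begin{proof}
Projection to the last block identifies $\ker Z_i$ with $\ker X^i$. So $\rk Z_i = (i-1)n + \rk X^i$, which gives the second statement.

The first $j$ block rows are supported in the first $j$ block columns. Within these blocks, we selected $n - m_j$ more columns than rows. Hence each nonzero term of $\Delta_\gamma$ uses exactly $n - m_j$ entries of the $j$th identity block. Let $E_j$ be the set of their positions, and let $E_0 = E_i = \emptyset$. Grouping terms,
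$$
\Delta_\gamma = \sum_{E_1, \dots, E_{i-1}} \pm \prod_{j=1}^{i} \big[\, (R_j \cup (m_{j-1},n]) \setminus E_{j-1} \ \big|\ (C_j \cup (m_j,n]) \setminus E_j \,\big],
$$
where $E_j$ ranges over the subsets of $(C_j \cap R_{j+1}) \cup (m_j,n]$ of size $n - m_j$. The choice $E_j = (m_j,n]$ removes the largest possible indices and gives $\prod_j [R_j|C_j]$. By~\eqref{EQ: compare}, every other choice gives a smaller leading monomial.
\end{proof}

\subsection{Taking $p$th roots of leading monomials}

In this subsection $\kk$ has characteristic $p > 0$. On a polynomial ring $\kk[z_1, \dots, z_N]$, let $\Tr_z$ be the additive map with
$$
\Tr_z\big(c \, m^p (z_1 \cdots z_N)^{p-1}\big) = c^{1/p} \, m
$$
for scalars $c$ and monomials $m$, which kills all other terms. It satisfies $\Tr_z(f^p g) = f \Tr_z(g)$. Therefore $\Tr_z(\q^{[p]}) \subseteq \q$ for any ideal $\q$, where $\q^{[p]}$ is generated by the $p$th powers of the elements of $\q$.

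Let $\sw_k$ and $\se_k$ denote the $k \times k$ minors in the southwest and southeast corners of a matrix. In the ring $S[t]$, put
$$
Y := L^{-1}XL, \qquad \sigma := \prod_{k=1}^{n-1} \sw_k(Y), \qquad \theta := \prod_{k=1}^{n} \se_k(X).
$$
Let $\chi \in S$ be the coefficient of $\prod_{a>b} t_{ab}^{p-1}$ in $\sigma^{p-1}$. Define
$$
\varphi: S \longrightarrow S, \qquad \varphi(g) := \Tr_x(\chi \, \theta^{p-1} g).
$$

\begin{lemma}
\label{L: chi}
The following hold.
\begin{enumerate}
\item If $\leading_<(g) = m^p$ for a monomial $m$, then $\leading_<(\varphi(g)) = m$.
\item For $g \in S$, we have $\varphi(g) = \Tr_{x,t}\big((\sigma\theta)^{p-1} g\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $C \subseteq [n]$, let $P_C$ be the flag minor of $L$ with rows $C$ and columns $1, \dots, |C|$. The Cauchy--Binet formula and Jacobi's formula for the minors of $L^{-1}$ give
\begin{equation}
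\label{EQ: CB}
\sw_k(Y) = \sum_{|R| = |C| = k} \pm P_{[n] \setminus R} \, P_C \, [R|C].
\end{equation}

(1) By~\eqref{EQ: CB}, $\chi$ is a linear combination of products of minors of $X$, with $p-1$ minors of each size $1, \dots, n-1$. By~\eqref{EQ: compare}, the product in which every minor has $R = C = [k]$ has a strictly larger leading monomial than all the others. That monomial is $\prod_{a+b \leq n} x_{ab}^{p-1}$. Since $P_{[k]} = 1$, the coefficient of this product is, up to sign, the coefficient of $\prod t_{ab}^{p-1}$ in $\prod_{k=1}^{n-1} P_{(k,n]}^{\,p-1}$.

Give $t_{ab}$ the weight $(a-b)^2$. By the rearrangement inequality, the unique term of least weight in $P_{(k,n]}$ is $\prod_{a-b=k} t_{ab}$. So the coefficient in question is $\pm 1$. We also have $\leading_<(\theta) = \prod_{a+b > n} x_{ab}$. Thus
$$
\leading_<(\chi\,\theta^{p-1} g) = m^p \prod_{a,b} x_{ab}^{p-1}.
$$
The map $\Tr_x$ sends this monomial to $m$, and it sends each smaller monomial to $0$ or to a monomial smaller than $m$.

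(2) The $t_{ab}$ are coordinates on the open Schubert cell of the complete flag variety $\mathrm{Fl}_n$. Specialize $X$ to any matrix over $\kk$. By~\eqref{EQ: CB}, $\sigma$ becomes a combination of products with two flag minors of each size $1, \dots, n-1$. So it extends to a global section of the anticanonical bundle $\omega^{-1}$ of $\mathrm{Fl}_n$.

On a smooth variety, a global section of $\omega^{1-p}$ defines an additive endomorphism of the structure sheaf. In coordinates $t$, the section $f\,(dt)^{1-p}$ acts by $g \mapsto \Tr_t(fg)$; see~\cite[\S 1.3]{BK}. Therefore $\Tr_t(\sigma^{p-1})$ extends to a regular function on $\mathrm{Fl}_n$, and must be constant.

This holds for every specialization of $X$. So for each monomial $m \neq 1$ in the $t_{ab}$, the coefficient of $m^p \prod t_{ab}^{p-1}$ in $\sigma^{p-1} \in S[t]$ is zero. Since $\theta^{p-1} g$ does not involve $t$, statement (2) follows.
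\end{proof}

\begin{lemma}
\label{L: compatible}
We have $\varphi(\I_{n,\lambda}) \subseteq \I_{n,\lambda}$.
\end{lemma}

\begin{proof}
Let $D = (n - \alpha, n] \times [\beta]$ be a southwest rectangle. Let $\q_D \subseteq S[t]$ be generated by the $\alpha\beta$ entries of $Y$ in $D$. Let $\delta_c$ be the number of cells $(a,b) \in D$ with $a - b = c$. For $1 \leq k \leq n$, a direct count gives
$$
\delta_{n-k} = \max\{0,\ \min(k,\beta) - \max(0, k - \alpha)\}, \qquad \delta_{k-n} = \max\{0,\ k - (n - \alpha) - (n - \beta)\}.
$$
We use these numbers to bound the order of vanishing of each factor of $\sigma\theta$.
\begin{itemize}
\item A term of $\sw_k(Y)$ has $\min(k,\beta)$ entries in the columns of $D$, and $\max(0,k-\alpha)$ entries outside the rows of $D$. So $\sw_k(Y) \in \q_D^{\,\delta_{n-k}}$.
\item A term of any $k \times k$ minor of $Y$ has at most $n - \alpha$ entries outside the rows of $D$, and at most $n - \beta$ outside its columns. By Cauchy--Binet, $\se_k(X)$ is a $\kk[t]$-linear combination of such minors. So $\se_k(X) \in \q_D^{\,\delta_{k-n}}$.
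\end{itemize}
Each diagonal of the grid is used once, so $\sigma\theta \in \q_D^{\alpha\beta}$. By the pigeonhole principle,
$$
(\sigma\theta)^{p-1} \q_D \ \subseteq \ \q_D^{(p-1)\alpha\beta + 1} \ \subseteq \ \q_D^{[p]}.
$$
Let $\q := \q_{D_1} + \cdots + \q_{D_\ell}$. Adding these containments gives $(\sigma\theta)^{p-1}\q \subseteq \q^{[p]}$.

The ring $S[t]$ is also the polynomial ring in $t$ and the entries of $Y$, so the map $S \to S[t]/\q$ is the map $\psi$ of~\eqref{EQ: psi}. Hence $\I_{n,\lambda} = \q \cap S$. For $g \in \I_{n,\lambda}$, Lemma~\ref{L: chi}(2) gives $\varphi(g) \in \Tr_{x,t}(\q^{[p]}) \subseteq \q$. As $\varphi(g) \in S$, we are done.
\end{proof}

Choose $e$ with $p^e \geq \ell$. For a forbidden spiral $\gamma$ of length $i$ with support $F$, define
\begin{equation}
\label{EQ: g}
g_\gamma := \varphi^e\left( \frac{(x^F)^{p^e}}{x^{A_1} \cdots x^{A_i}} \, \Delta_\gamma \right).
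\end{equation}
The fraction is a monomial because $i \leq p^e$. By Lemmas~\ref{L: minor}, \ref{L: chi} and~\ref{L: compatible}, we have $g_\gamma \in \I_{n,\lambda}$ and $\leading_<(g_\gamma) = x^F$.

\subsection{The main theorem}

We return to a field of any characteristic.

\begin{thm}
\label{T: main}
Let $<$ be an admissible order.
\begin{enumerate}
\item We have $\leading_<(\I_{n,\lambda}) = \M_{n,\lambda}$. Thus the monomials whose support contains the support of no forbidden spiral form a basis of $\kk[\X_{n,\lambda}]$.
\item We have $\I^0_{n,\lambda} = \bigcap_{w \in \W_{n,\lambda}} I_w$. Thus $\X_{n,\lambda}$ degenerates to the reduced union of the $\Omega_w$ with $w \in \W_{n,\lambda}$.
\item There is a set of polynomials with integer coefficients and leading coefficient $1$ which is the reduced Gr\"{o}bner basis of $\I_{n,\lambda}$ for every $\kk$ and every admissible order.
\end{enumerate}
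In positive characteristic, the polynomials $g_\gamma$ of~\eqref{EQ: g} form a Gr\"{o}bner basis of $\I_{n,\lambda}$.
\end{thm}

\begin{proof}
In positive characteristic, the $g_\gamma$ show that $\M_{n,\lambda} \subseteq \leading_<(\I_{n,\lambda})$. Over any field, a monomial $m$ lies in $\leading_<(\I_{n,\lambda})$ exactly when $\psi(m)$ is a linear combination of the $\psi(m')$ with $m' < m$ and $\deg m' = \deg m$. This is an equality between the ranks of two integer matrices. These ranks are the same in characteristic zero as in every large characteristic. So the containment holds in characteristic zero as well. Now Proposition~\ref{P: first} and Lemma~\ref{L: main} give (1), (2) and the last statement.

For (3), fix a degree and consider $\psi$ over $\mathbb{Z}$. By (1), the images of the monomials outside $\M_{n,\lambda}$ are linearly independent modulo every prime. So an integer polynomial in their $\mathbb{Q}$-span lies in their $\mathbb{Z}$-span. By (1) in characteristic zero, this applies to $\psi(m)$ for every monomial $m$ of that degree. Hence, for each minimal generator $m$ of $\M_{n,\lambda}$, the kernel of $\psi$ contains a polynomial
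$$
m - \sum_{m' \notin \M_{n,\lambda}} c_{m'} \, m', \qquad c_{m'} \in \mathbb{Z}.
$$
For any $\kk$ and any admissible order, its leading monomial lies in $\M_{n,\lambda}$, and so equals $m$. These polynomials form the reduced Gr\"{o}bner basis.
\end{proof}

\begin{exa}
If the antidiagonals of a forbidden spiral are disjoint, then $\Delta_\gamma$ already has leading monomial $x^F$ over every field. For the second spiral of Example~\ref{E: 22},
$$
\pm\Delta_\gamma = x_{12}\,[12|34] + x_{13}\,[13|34] + x_{14}\,[14|34],
$$
with leading monomial $x_{12}x_{14}x_{23}$.

For a spiral with an overlap, let $n = 2$, $\lambda = (1,1)$, $m_1 = 1$ and $A_1 = A_2 = \{(1,1)\}$. Then $-\Delta_\gamma = x_{11}^2 + x_{12}x_{21}$ is an entry of $X^2$. Here $\sigma = x_{21} + t_{21}(x_{22} - x_{11}) - t_{21}^2x_{12}$. For $p = 2$ we get $\chi = x_{11} + x_{22}$ and
$$
g_\gamma = \Tr_x\big( (x_{11} + x_{22}) \, x_{22} \, (x_{11}x_{22} + x_{12}x_{21})(x_{11}^2 + x_{12}x_{21}) \big) = x_{11} + x_{22}.
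$$
So $\varphi$ recovers the trace of $X$ from an entry of $X^2$.
\end{exa}

\begin{rem}
Most of our leading monomials vanish on diagonal matrices. So Theorem~\ref{T: main} is the analogue of Yu's theorem~\cite{Y} for the full rank variety, and does not restrict to it.
\end{rem}

\section{Applications and an extension}
\label{S: applications}

\subsection{Degrees and conjugacy classes}

Grade $S$ by $\deg x_{ab} = \hbar + z_a - z_b$. The multidegree of $\X_{n,\lambda}$ for this grading is its equivariant class for scaling and conjugation.

\begin{cor}
The multidegree and the degree of $\X_{n,\lambda}$ are
$$
\sum_w \mathfrak{S}_w(z_1 + \hbar, \dots, z_n + \hbar;\ z_1, \dots, z_n) \qquad \textrm{and} \qquad \sum_w \mathfrak{S}_w(1, \dots, 1;\ 0, \dots, 0),
$$
where $w$ ranges over the elements of $\W_{n,\lambda}$ with $\operatorname{codim} \Omega_w = \sum_i \lambda_i^2$.
\end{cor}

\begin{proof}
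Multidegrees are preserved by passing from $\I_{n,\lambda}$ to $\I^0_{n,\lambda}$, and they are additive over the top-dimensional components~\cite[Chapter 8]{MS}. By Theorem~\ref{T: main}(2) and Lemma~\ref{L: param}, these components are the stated $\Omega_w$, each with multiplicity one. Now apply Theorem~\ref{T: KM}.
\end{proof}

The codimension of $\Omega_w$ is the length of $w$, and $\mathfrak{S}_w(1;0)$ counts the reduced pipe dreams of $w$ \cite[Chapters 15 and 16]{MS}. So the degree of a nilpotent orbit closure is a number of pipe dreams.

\begin{exa}
In Example~\ref{E: 22} there are six terms. They are the partial permutations with supports $\{(1,3),(2,4)\}$, $\{(1,2),(3,4)\}$ and $\{(1,2),(4,3)\}$, and their transposes. The degree is $2(1 + 7 + 6) = 28$.
\end{exa}

For the next corollary we use Weyman's theorem~\cite{W}, which is not needed elsewhere in this paper. Let $|\lambda| = n$ and $\kk = \mathbb{C}$, and put $d_k := \lambda'_{n-k+1} + \lambda'_{n-k+2} + \cdots$. The theorem states that $\I_{n,\lambda}$ is generated by the coefficients of $z^j$, for $j < d_k$, in the $k \times k$ minors of $z - X$, where $1 \leq k \leq n$.

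\begin{cor}
Let $\mathcal{C}$ be any conjugacy class of complex $n \times n$ matrices. Let $\lambda'_1 \geq \lambda'_2 \geq \cdots$ be the degrees of its invariant factors. For an admissible order refining the degree, the ideal of $\overline{\mathcal{C}}$ has initial ideal $\M_{n,\lambda}$.
\end{cor}

\begin{proof}
We recall the classical degeneration of $\overline{\mathcal{C}}$ to $\X_{n,\lambda}$. On $\mathcal{C}$, all $k \times k$ minors of $z - X$ are divisible by one monic polynomial of degree $d_k$. The coefficients of the remainders vanish on $\mathcal{C}$, and their top degree forms are Weyman's generators. So the ideal of top degree forms of $I(\overline{\mathcal{C}})$ contains the prime ideal $\I_{n,\lambda}$. Both have codimension $\sum_i \lambda_i^2$, so they are equal. Now apply Theorem~\ref{T: main}(1).
\end{proof}

\subsection{Cyclic quivers}

Fix $h \geq 1$ and integers $n_q \geq 0$ for $q \in \mathbb{Z}/h\mathbb{Z}$. Let $X_q$ be a generic $n_q \times n_{q+1}$ matrix. Let $\X$ be the set of tuples satisfying finitely many conditions
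$$
\rk (X_q X_{q+1} \cdots X_{q+i-1}) \leq r_{q,i}, \qquad r_{q,i} \geq 0,
$$
and let $\I$ be its vanishing ideal. These loci include the orbit closures of nilpotent representations of the cyclic quiver, and the quiver loci of~\cite{KMS}.

A spiral of length $i$ starting at $q$ has $m_0 = n_q$, $m_i = n_{q+i}$ and $0 \leq m_j \leq n_{q+j}$, and its antidiagonal $A_j \subseteq [m_{j-1}] \times [m_j]$ consists of cells of $X_{q+j-1}$. It is forbidden if $r_{q,i}$ is prescribed and the value exceeds it. The supports of forbidden spirals generate a monomial ideal $\M$. An order is admissible if it is admissible on each matrix. Let $\W$ be the set of tuples of partial permutations in $\X$, and let $\Omega_w := \prod_q \Omega_{w_q}$.

\begin{thm}
Statements (1), (2) and (3) of Theorem~\ref{T: main} hold for $\X$, $\I$, $\M$ and $\W$.
\end{thm}

\begin{proof}
We list the changes to each step.

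In Lemma~\ref{L: limit}, choose unitriangular matrices $L_q$ and $U_q$ at each vertex $q$. Conjugation becomes base change by $P_q = dL_qd^{-2}U_q^{-1}d$, and the limit point is $(L_q w'_q U_{q+1})_q$. The ideal of $\Omega_w$ has initial ideal $\sum_q J_{w_q}$, so Lemma~\ref{L: main} is unchanged.

In Lemma~\ref{L: Step 2}, we bound the rank of each product $w_q \cdots w_{q+i-1}$. Induct on $\sum_q n_q$, and then on the total index sum of the nonzero rows. If no $v_q$ has a zero row, then $n_q \leq n_{q+1}$ for all $q$, so every $v_q$ is a permutation and $w = v$ works. In Case 1, left multiplication by $s$ acts on $v_q$, while right multiplication and the operations $\pm$ act on $v_{q-1}$. The index $j$ is then avoided at the vertex $q$, and $sw's$ is a base change at $q$. In Case 2, every $v_q$ has its nonzero rows on top. Take $\bar v_q$ to be its northwest corner of size $\rk v_q \times \rk v_{q+1}$, and extend each $\bar w_q$ as before. This proves the first containment.

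In Lemma~\ref{L: minor}, put $X_q, \dots, X_{q+i-1}$ on the diagonal of $Z_i$. To replace Lemma~\ref{L: param}, let $i$ range up to the largest prescribed length. Consider all arrays $0 = c_{q,0} \leq c_{q,1} \leq \cdots \leq n_q$ with $c_{q+i,i} \geq n_{q+i} - r_{q,i}$ for each prescribed condition. Let $H_c$ be the space of tuples in which $X_q$ vanishes on every rectangle $(c_{q,i-1}, n_q] \times [c_{q+1,i}]$. Then $H_c \subseteq \X$. Each point of $\X$ moves into some $H_c$ after choosing bases adapted to the kernels of the products $X_{q-i} \cdots X_{q-1}$. So $\I$ is the common kernel of finitely many substitutions $X_q \mapsto L_q Y_q L_{q+1}^{-1}$, $Y \in H_c$, all defined over $\mathbb{Z}$.

Suppose the characteristic is $p$ and all $n_q$ are equal. Put $Y_q = L_q^{-1} X_q L_{q+1}$, and take $\sigma$ and $\theta$ to be the products over $q$ of the previous ones. Each $L_q$ again contributes two flag minors of each size to $\sigma$. So Lemma~\ref{L: chi} holds, with a product of flag varieties in part (2). The proof of Lemma~\ref{L: compatible} shows that $\varphi$ preserves each of the kernels, hence also $\I$. Formula~\eqref{EQ: g}, with $e$ large, gives $\M \subseteq \leading_<(\I)$.

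If the $n_q$ differ, add rows at the bottom and columns on the right to make all matrices square of one size, keeping the same rank conditions. Weight each variable by the number of added cells weakly northwest of it in its matrix. Compare monomials by degree, then by weight with smaller weight counting as larger, then by $<$ on the old variables, and finally lexicographically. This order is admissible, and forbidden spirals stay forbidden. Setting the new variables to zero in $g_\gamma$ gives an element of $\I$ with the same leading monomial. So $\M \subseteq \leading_<(\I)$ in all cases.

The proof of Theorem~\ref{T: main} now applies, with the product of the substitutions in place of $\psi$.
\end{proof}

\begin{thebibliography}{KKR19}

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"{a}user, 2005.

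\bibitem[DP81]{DP} C.~De Concini and C.~Procesi, Symmetric functions, conjugacy classes and the flag variety, \emph{Invent. Math.} 64 (1981), 203--219.

\bibitem[ES89]{ES} D.~Eisenbud and D.~Saltman, Rank varieties of matrices, in \emph{Commutative algebra (Berkeley, 1987)}, MSRI Publ. 15, Springer, 1989, 173--212.

\bibitem[GP93]{GPf} M.~Geck and G.~Pfeiffer, On the irreducible characters of Hecke algebras, \emph{Adv. Math.} 102 (1993), 79--94.

\bibitem[Gri21]{G} S.~T. Griffin, Ordered set partitions, Garsia--Procesi modules, and rank varieties, \emph{Trans. Amer. Math. Soc.} 374 (2021), 2609--2660.

\bibitem[HT08]{HT} X.~He and J.~F. Thomsen, Frobenius splitting and geometry of $G$-Schubert varieties, \emph{Adv. Math.} 219 (2008), 1469--1512.

\bibitem[Hua20]{Hu} H.~Huang, Minimal set of generators of ideals defining nilpotent orbit closures, arXiv:2008.03166.

\bibitem[KKR19]{KKR} R.~Kinser, A.~Knutson and J.~Rajchgot, Three combinatorial formulas for type $A$ quiver polynomials and $K$-polynomials, \emph{Duke Math. J.} 168 (2019), 505--551.

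\bibitem[Knu09]{K} A.~Knutson, Frobenius splitting, point-counting, and degeneration, arXiv:0911.4941.

\bibitem[KM05]{KM} A.~Knutson and E.~Miller, Gr\"{o}bner geometry of Schubert polynomials, \emph{Ann. of Math.} 161 (2005), 1245--1318.

\bibitem[KMS06]{KMS} A.~Knutson, E.~Miller and M.~Shimozono, Four positive formulae for type $A$ quiver polynomials, \emph{Invent. Math.} 166 (2006), 229--325.

\bibitem[MK92]{MK} V.~B. Mehta and W.~van der Kallen, A simultaneous Frobenius splitting for closures of conjugacy classes of nilpotent matrices, \emph{Compositio Math.} 84 (1992), 211--221.

\bibitem[MS05]{MS} E.~Miller and B.~Sturmfels, \emph{Combinatorial commutative algebra}, Grad. Texts in Math. 227, Springer, 2005.

\bibitem[Str87]{Str} E.~Strickland, On the variety of projectors, \emph{J. Algebra} 106 (1987), 135--147.

\bibitem[Stu90]{Stu} B.~Sturmfels, Gr\"{o}bner bases and Stanley decompositions of determinantal rings, \emph{Math. Z.} 205 (1990), 137--144.

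\bibitem[Tan82]{Ta} T.~Tanisaki, Defining ideals of the closures of the conjugacy classes and representations of the Weyl groups, \emph{T\^{o}hoku Math. J.} 34 (1982), 575--585.

\bibitem[Wey89]{W} J.~Weyman, The equations of conjugacy classes of nilpotent matrices, \emph{Invent. Math.} 98 (1989), 229--245.

\bibitem[Yu23]{Y} T.~Yu, Constructing a Gr\"{o}bner basis of Griffin's ideal, arXiv preprint, July 2023.

\bibitem[Zel85]{Z} A.~V. Zelevinsky, Two remarks on graded nilpotent classes, \emph{Russian Math. Surveys} 40 (1985), 249--250.

\end{thebibliography}
\end{document}
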